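\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Var}{Var}

\title{Size of the connected clusters of the planar voter model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the size of the connected clusters of the two-dimensional voter model at large times, when connectivity is that of the triangular lattice or of $\mathbb{Z}^2$ with one diagonal in each face. If the initial opinions are independent with density $\rho$, the cluster of the origin at time $t$ has about $t^{Z}$ sites, where $-\log Z$ is the last passage time at $1/2$ of a Fisher--Wright diffusion, and the density of infinite clusters of ones tends to $(2\rho-1)^+$. For the model started from a single $1$, we obtain the distribution of the sizes of the pieces into which the surviving opinion is broken. We also prove that the stationary chordal interface converges to a hyperbolic geodesic. The main step is a percolation threshold which is sharp uniformly in time.
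\end{abstract}

\maketitle

\section{Introduction, notation and statement of results}

In dimension two, the voter model of \cite{CS}, \cite{HL} clusters: the probability that two given voters agree tends to $1$. Much work has gone into measuring the regions where one opinion prevails. Suppose that a single site has opinion $1$ at time $0$. Bramson and Griffeath \cite{BG} found the probability that this opinion survives and the number of sites it then holds. Its shape is described by super-Brownian motion \cite{CDP}, \cite{BCLG}, and Merle \cite{M} used this description to find the probability that it ever reaches a given distant site. For independent initial opinions, Cox and Griffeath \cite{CG} showed that the proportion of ones at time $t$ in a box of side $t^{\alpha/2}$ behaves, as a function of $\log(1/\alpha)$, like a Fisher--Wright diffusion. Bramson, Cox and Griffeath \cite{BCG} found the size of the largest square around the origin in which all voters agree.

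These results do not give the size of a cluster in the ordinary sense, that of a connected set of voters who agree. Connectivity can be read neither from the limiting measures nor from a bounded number of dual walks. The connected clusters and their boundaries have been studied numerically in \cite{TCP}, \cite{HMN}, \cite{GP}. R\'ath and Valesin \cite{RV} studied percolation for the stationary measures in dimension $d\geq 3$. In the plane, Alves and Baldasso \cite{AB} proved a sharp threshold at each fixed time. As far as we know, the size of the connected clusters as $t\to\infty$ has not been determined. This is the problem we consider here.

Let $\LL$ be one of the following triangulations of the plane:
\begin{itemize}
\item the triangular lattice, with edges of length $1$, some of them horizontal;
\item the lattice $\mathbb{Z}^2$, where in each unit square we add the diagonal joining the two corners whose coordinates have an even sum.
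\end{itemize}
The edges of $\LL$ serve only to define connectivity. The dynamics is given by an irreducible jump kernel $p$ with finite support and $p(0)=0$, invariant under the rotations and reflections of $\LL$ that fix $0$. At rate $p(y-x)$, the voter at $x$ copies the voter at $y$. The classical nearest-neighbour models on $\mathbb{Z}^2$ and on the triangular lattice are both included.

We write $\eta_t\in\{0,1\}^{\LL}$ for the state at time $t$. Under $P_\rho$ the initial opinions are independent and equal to $1$ with probability $\rho$. Under $P_\zeta$ the initial state is the configuration $\zeta$. The cluster $\mathcal{C}_t(x)$ is the connected component of $x$ in $\{y:\eta_t(y)=\eta_t(x)\}$, and $r_t(x)=\sup\{|y-x|:y\in\mathcal{C}_t(x)\}$ is its radius. Let $Y$ be the Fisher--Wright diffusion $dY_\tau=\sqrt{Y_\tau(1-Y_\tau)}\,dW_\tau$, started from $y$ under $\mathbf{P}_y$. For $0<\alpha<1$, set
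$$F_y(\alpha)=\mathbf{P}_y\big(Y_\tau=\tfrac12\ \text{ for some }\tau\geq\log(1/\alpha)\big).$$

\begin{theorem}\label{main}
For every $\rho\in(0,1)$ and $\alpha\in(0,1)$,
$$\lim_{t\to\infty}P_\rho\big(|\mathcal{C}_t(0)|\leq t^\alpha\big)=\lim_{t\to\infty}P_\rho\big(r_t(0)\leq t^{\alpha/2}\big)=F_\rho(\alpha).$$
Moreover,
$$\lim_{t\to\infty}P_\rho\big(\eta_t(0)=1,\ |\mathcal{C}_t(0)|=\infty\big)=(2\rho-1)^+.$$
\end{theorem}

Since $F_\rho(1-)=1-|2\rho-1|$, this describes the whole limit law of the exponent $\log|\mathcal{C}_t(0)|/\log t$. The law is explicit. For instance, with $b_k=4^{-k}\binom{2k}{k}$,
$$F_{1/2}(\alpha)=\sum_{k\geq0}\frac{4k+3}{(2k+2)^2}\,b_k^2\,\alpha^{(k+1)(2k+1)}=\frac34\alpha+\frac7{64}\alpha^6+\frac{11}{256}\alpha^{15}+\cdots$$

Next we start from a single $1$ at the origin, as in \cite{M}. Let $\xi^0_t$ be the set of ones at time $t$, let $p_t=P(\xi_t^0\neq\emptyset)$, and let $N_t(\alpha)$ be the number of sites $x\in\xi^0_t$ with $r_t(x)\leq t^{\alpha/2}$. Define
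$$G(\alpha)=\sum_{k\geq0}(-1)^k\,\frac{4k+3}{2k+2}\,b_k\,\alpha^{(k+1)(2k+1)}=\frac32\alpha-\frac78\alpha^6+\frac{11}{16}\alpha^{15}-\cdots$$

\begin{theorem}\label{single}
For every $\alpha\in(0,1)$, $\ E\big|N_t(\alpha)-G(\alpha)|\xi^0_t|\big|\to0$ as $t\to\infty$.
\end{theorem}

Recall that $E|\xi_t^0|=1$ and that, given survival, $p_t|\xi_t^0|$ is asymptotically exponential \cite{BG}. Theorem \ref{single} thus says that, given survival, the proportion of $\xi^0_t$ lying in connected pieces of radius at most $t^{\alpha/2}$ converges in probability to $G(\alpha)$.

Our third result concerns interfaces. Let $U$ be a bounded convex open set, and let $\Delta$ be a line that meets $U$. Freeze the voters outside $NU$, with opinion $1$ on one side of $N\Delta$ and $0$ on the other. In the stationary state, let $\Gamma_N$ be the unique bi-infinite path of the dual lattice that separates ones from zeros. Let $\Gamma$ be the union of $\Delta\setminus U$ and the hyperbolic geodesic of $U$ joining the two points of $\Delta\cap\partial U$.

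\begin{theorem}\label{interface}
The Hausdorff distance between $N^{-1}\Gamma_N$ and $\Gamma$ tends to $0$ in probability.
\end{theorem}

This is the chordal interface of Holmes, Mohylevskyy and Newman \cite{HMN}; see also \cite{GP}. Its scaling limit is therefore deterministic, unlike those of critical percolation and of the Ising model. For a rhombus cut along a diagonal, the limit is that diagonal.

The three theorems rest on the following estimate. Let $B(z,L)$ be the open disc with centre $z$ and radius $L$. For $i\in\{0,1\}$, let $\DD^i(z,L)$ be the set of configurations in which every connected set of sites of $B(z,L)$ with opinion $1-i$ has diameter less than $L/10$.

\begin{theorem}\label{sharp}
There are constants $K$ and $L_0$ such that, if $L\geq L_0$, $t\leq L^2(\log L)^{-K}$ and $\rho\geq\frac12+(\log L)^{-2}$, then for every $z$,
$$P_\rho\big(\eta_t\in\DD^1(z,L)\big)\geq1-L^{-10}.$$
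\end{theorem}

The point is that the threshold at $1/2$ is already sharp on the scale $\sqrt t$, up to logarithmic factors. The general scheme of the proof, through the OSSS inequality, is that of \cite{DRT} and \cite{AB}. It requires comparing the influence of the dynamics in a box with the influence of the initial opinions. A comparison by local modification loses a factor that is at least a power of $t$, which is too much here. Instead, we mark a small random fraction of the initial voters and resample only the competition between their descendants. This changes few families, and yet it accounts for a definite fraction of the variance (Lemma \ref{resample}).

We use in an essential way that $\LL$ is a triangulation. For the four-neighbour adjacency on $\mathbb{Z}^2$, the clusters are contained in ours, so Theorem \ref{main} bounds their size from above. We do not know whether the same limit law holds in that case.

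Section 2 collects preliminary results. Theorem \ref{sharp} is proved in Section 3 and extended there to general initial states. Theorems \ref{main}, \ref{single} and \ref{interface} are proved in Section 4. Section 5 contains the proofs of the lemmas of Section 2.

\section{Further notation and preliminary results}

The positive constants $c,C$ depend only on $\LL$ and $p$, and may change from line to line. A disc is often identified with its set of sites.

\subsection{Duality}
We use the graphical construction. An \emph{arrow at $x$} is a triple $(x,y,s)$ such that $x$ copies $y$ at time $s$. The arrows form a Poisson process with intensity $p(y-x)\,ds$. Following them backwards from $(x,t)$ gives the \emph{dual path} of $x$, whose position at time $0$ is the \emph{ancestor} of $x$. The dual paths are coalescing random walks with kernel $p$, and $\eta_t(x)$ is the initial opinion of the ancestor of $x$. We write $\omega$ for the collection of the initial opinions and the arrows, and $(\mathcal{F}_s)$ for its filtration. By Harris' inequality \cite{H}, the law of $\eta_t$ under $P_\rho$ is positively associated.

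The probability $p_s$ that a site has descendants after time $s$ is also the density of the dual system at time $s$. It satisfies
\begin{equation}\label{ps}
p_s\leq C\log(2+s)/(1+s).
\end{equation}
The proof in \cite{BG} applies to our kernels. Pair off the dual particles in boxes of area $4/p_s$. Each pair meets within time $1/p_s$ with probability at least $c/\log(2/p_s)$. Hence $p_{s+1/p_s}\leq p_s(1-c/\log(2/p_s))$, which gives (\ref{ps}). We also use Arratia's inequality \cite[Lemma 1]{A}: two given distinct sites both have descendants after time $s$ with probability at most $p_s^2$.

\subsection{Random walk estimates}
Let $(Z_s)$ be the rate $1$ walk with kernel $p$ started from $0$. Let $q_s$ be its transition function and $Q_s$ its semigroup. The following bounds are standard (see \cite{LL}). For $s\geq1$, $r>0$ and $0\leq\zeta\leq1$,
\begin{gather}
q_s(x)\leq C/s,\qquad |Q_s\zeta(x)-Q_s\zeta(y)|\leq C|x-y|/\sqrt s,\label{lip}\\
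P\Big(\sup_{u\leq s}|Z_u|\geq r\Big)\leq C\exp\big(-c\min(r^2/s,r)\big).\label{exit}
\end{gather}
Let $m(s,\sigma)$ be the probability that two independent copies of $Z$ occupy the same site at some time in $[s,\sigma]$. Set $g(u)=\int_0^uq_{2v}(0)\,dv$. The Markov property at the first such time gives
$$g(\sigma)-g(s)\leq m(s,\sigma)\,g(\sigma)\leq g(2\sigma)-g(s).$$
By the local limit theorem, $g(u)$ is a positive multiple of $\log u$ up to a bounded error. Therefore
\begin{equation}\label{meet}
m(s,\sigma)=1-\frac{\log s}{\log\sigma}+O\Big(\frac1{\log\sigma}\Big),\qquad 2\leq s\leq\sigma.
\end{equation}

\subsection{The Fisher--Wright diffusion}
The diffusion is absorbed at a point $Y_\infty\in\{0,1\}$. Started from $y$, it hits $1/2$ with probability $2\min(y,1-y)$, so that $F_y(e^{-\tau})=2\,\mathbf{E}_y[\min(Y_\tau,1-Y_\tau)]$. Kimura \cite{K} showed that the density of $Y_\tau$ on $(0,1)$ is
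$$k_\tau(y,z)=4y(1-y)\sum_{n\geq1}\frac{2n+1}{n(n+1)}\,\mathsf{P}_n'(1-2y)\,\mathsf{P}_n'(1-2z)\,e^{-n(n+1)\tau/2},$$
where the $\mathsf{P}_n$ are the Legendre polynomials. Tanaka's formula gives $F_y(e^{-\tau})=\frac12\int_\tau^\infty k_u(y,\frac12)\,du$, that is,
$$F_y(\alpha)=4y(1-y)\sum_{n\geq1}\frac{2n+1}{n^2(n+1)^2}\,\mathsf{P}_n'(1-2y)\,\mathsf{P}_n'(0)\,\alpha^{n(n+1)/2}.$$
We have $\mathsf{P}'_{2k}(0)=0$, $\mathsf{P}_{2k+1}'(0)=(-1)^k(2k+1)b_k$, and $|\mathsf{P}'_n|\leq\mathsf{P}_n'(1)=n(n+1)/2$ on $[-1,1]$. This yields the series for $F_{1/2}$. It also shows that
$$\Phi(y,\alpha):=F_y(\alpha)/(2y)\in[0,1]$$
extends continuously to $[0,1]\times(0,1)$, with $\Phi(0,\alpha)=G(\alpha)$. Finally, $\mathbf{P}_y(Y_\tau>0)\to0$ as $y\to0$, for each $\tau>0$.

\subsection{The local density}
For fixed $t$ and $0\leq\sigma\leq t$, set
$$M_\sigma=Q_\sigma\eta_{t-\sigma}(0)=E[\eta_t(0)\mid\mathcal{F}_{t-\sigma}].$$
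This is the density of ones on the scale $\sqrt\sigma$. It is a martingale as $\sigma$ decreases, and $M_0=\eta_t(0)$. The next two lemmas are proved in Section 5.

\begin{lemma}\label{conc}
Let $2\leq s\leq\sigma$ and $\beta=C\log(2\sigma/s)/\log s$, where $C$ is large enough. For every $\zeta$, every site $x$ and every integer $k\geq1$, the variable $X=Q_s\eta_{\sigma-s}(x)$ satisfies
$$P_\zeta\big(|X-E_\zeta X|>3k\sqrt\beta\big)\leq4^{-k}.$$
The same holds if some of the voters are frozen.
\end{lemma}

\begin{lemma}\label{FW}
Let $\zeta_t$ be configurations such that $Q_t\zeta_t(0)\to y$ as $t\to\infty$. Under $P_{\zeta_t}$, the process $Y^t_\tau=M_{t^{\exp(-\tau)}}$, $\tau\geq0$, converges in law to $Y$ under $\mathbf{P}_y$, for the topology of locally uniform convergence.
\end{lemma}

Lemma \ref{FW} is a version of the theorem of Cox and Griffeath \cite{CG} for arbitrary initial states.

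\subsection{Two tools from percolation theory}
For a probability measure on $\{0,1\}^{\LL}$, let $\kappa(n)$ be the probability that $B(0,2n)\setminus B(0,n)$ contains a circuit of ones around $0$.

\begin{lemma}\label{rsw}
There are $c,n_0>0$ such that $\kappa(n)\geq c$ for all $n\geq n_0$, whenever the measure is positively associated, invariant under the isometries of $\LL$, and invariant under the exchange of the two opinions.
\end{lemma}

This applies to $\eta_t$ under $P_{1/2}$, uniformly in $t$. It is a variant of the theorem of K\"ohler-Schindler and Tassion \cite{KST}, which is written for bond percolation on $\mathbb{Z}^2$. We adapt their argument to our two lattices in Section 5.

We also need the OSSS inequality \cite{OSSS}, in the form used in \cite{DRT}. Let $f$ be a $\{0,1\}$-valued function of finitely many independent variables $\omega_S$. Suppose that a randomized algorithm determines $f$ by revealing these variables one at a time, and that it reveals $\omega_S$ with probability $\delta_S$. Then
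\begin{equation}\label{osss}
\Var f\leq2\sum_S\delta_S\,E[\Var_Sf],
\end{equation}
where $\Var_S$ is the conditional variance given all the variables except $\omega_S$.

\section{The percolation threshold}

\subsection{Proof of Theorem \ref{sharp}}
For a finite set of sites $S$, let $\omega_S$ consist of the initial opinions in $S$ and the arrows at sites of $S$ up to time $t$. The key ingredient is the following lemma, whose proof we postpone.

\begin{lemma}\label{resample}
Let $\theta\in(0,1)$, and mark each site with probability $\theta$, independently of the other sites and of $\omega$. Under $P_\rho$, one can construct a copy $\hat\omega$ of $\omega$, with associated voter model $\hat\eta$, such that:
\begin{enumerate}
\item[(a)] $\hat\eta_t(x)=\eta_t(x)$, unless the $\omega$-dual path of $x$ visits $S$ and ends at a marked site;
\item[(b)] for every bounded function $f$ of $\eta_t$,
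$$E[\Var_Sf]\leq\theta^{-2}E\big[(f(\eta_t)-f(\hat\eta_t))^2\big].$$
\end{enumerate}
\end{lemma}

Let $K\geq10$, let $L$ be large, and let $t\leq L^2(\log L)^{-K}$. Set $\lambda=\log L$ and $R=(1+\sqrt t)\lambda^2$. Let $f$ be the indicator function of $\DD^1(z,L)$, which is increasing, and let $\Theta(\rho)=E_\rho[f(\eta_t)]$. We will prove that
\begin{equation}\label{diff}
\Theta(1-\Theta)\leq C\lambda^8(R/L)^c\,\Theta'+L^{-50}\qquad\text{on }[\tfrac12,\tfrac34],
\end{equation}
where $c$ and $C$ do not depend on $K$.

Let us first see why this is enough. Cover $B(z,L)$ by a bounded number of discs of radius $L/100$. If each of them is surrounded by a circuit of ones inside the disc of double radius, then $f=1$. Lemma \ref{rsw} and positive association thus give $\Theta\geq c$ on $[\frac12,1]$. Since $R/L\leq2\lambda^{2-K/2}$, we can fix $K$ so that the coefficient of $\Theta'$ in (\ref{diff}) is at most $\lambda^{-4}$. Then $\Theta'\geq c\lambda^4(1-\Theta)$ as long as $1-\Theta\geq L^{-10}$. Integrating over an interval of length $\lambda^{-2}$ gives the theorem.

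We turn to (\ref{diff}). Cut the plane into squares of side $R$, and call \emph{blocks} those which are within distance $R$ of $B(z,L)$. Our independent variables are the $\omega_S$, for $S$ a block, and one further variable containing the rest of $\omega$. Let $\mathcal{N}_S$ be the set of ancestors of those sites of $B(z,L)$ that are within distance $R$ of $S$.

\smallskip\noindent\emph{Step 1: a good event.} Let $\mathcal{G}$ be the event that no dual path from $B(z,2L)$ moves by more than $R$, and that $|\mathcal{N}_S|\leq\lambda^8$ for every block $S$. It depends only on the arrows. We claim that
\begin{equation}\label{good}
P(\mathcal{G}^c)\leq L^{-100}.
\end{equation}
By (\ref{exit}), the first condition fails with probability at most $CL^2e^{-c\lambda^2}$. For the second, let $b$ be the centre of $S$, and cut $[0,t]$ into $\lceil\lambda^2\rceil$ equal intervals. Let $n_j$ be the number of sites of $B(b,3R)$ whose voter at the start of the $j$-th interval has descendants at its end. The $n_j$ are independent, and $E[n_j]\leq C\lambda^7$ by (\ref{ps}). Hence $P(\min_jn_j>\lambda^8)\leq2^{-\lambda^2}$. When the first condition holds, $|\mathcal{N}_S|\leq\min_jn_j$. This proves (\ref{good}).

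\smallskip\noindent\emph{Step 2: the algorithm.} To find the opinion of a site, follow its dual path and reveal the variables it meets. Take a square grid of mesh $L/20$, shifted uniformly at random. Find the opinions of the sites of $B(z,L)$ within distance $2$ of the grid, and explore their clusters of zeros inside $B(z,L)$. A connected set of diameter at least $L/10$ must cross the grid, so this determines $f$.

On $\mathcal{G}$, the further variable is not revealed. Suppose that $\mathcal{G}$ holds and that a block with centre $b$ is revealed. Then either the grid passes within distance $2\sqrt{RL}$ of $b$, or a path of zeros joins $B(b,3R)$ to the complement of $B(b,\sqrt{RL})$. The first event has probability at most $C\sqrt{R/L}$.

For the second, consider the annuli with radii $4^jR$ and $2\cdot4^jR$ around $b$, for $j\geq1$ and $2\cdot 4^jR\leq\sqrt{RL}/2$. Here $b$ is rounded to a point equivalent to the origin of $\LL$. Let $\mathcal{E}_j$ be the event that the $j$-th annulus contains no circuit of ones around $b$ and that no dual path from it moves by more than $R$. The events $\mathcal{E}_j$ are independent. Each has probability at most $1-c$, by Lemma \ref{rsw} and because $\rho\geq1/2$. Therefore
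\begin{equation}\label{reveal}
\delta_S\leq C(R/L)^c\qquad\text{for every block }S.
\end{equation}

\smallskip\noindent\emph{Step 3: the influences.} Given the arrows, $f(\eta_t)$ is an increasing function of the initial opinions of finitely many ancestors. Let $I_a$ be the conditional probability that the initial opinion of $a$ is pivotal. By Russo's formula, $\Theta'=E\sum_aI_a$.

Apply Lemma \ref{resample} to a block $S$, with $\theta=\lambda^{-8}$. Let $\eta^+$ and $\eta^-$ be obtained from $\eta_t$ by giving opinion $1$, respectively $0$, to all descendants of the marked sites of $\mathcal{N}_S$. By (a), on $\mathcal{G}$ both $\eta_t$ and $\hat\eta_t$ lie between $\eta^-$ and $\eta^+$ in $B(z,L)$. Hence
$$(f(\eta_t)-f(\hat\eta_t))^2\leq f(\eta^+)-f(\eta^-)\qquad\text{on }\mathcal{G}.$$
Given the arrows, $\eta^+$ and $\eta^-$ arise from independent initial opinions. Their parameter is $\rho$ outside $\mathcal{N}_S$. On $\mathcal{N}_S$ it is $\rho+\theta(1-\rho)$ for $\eta^+$ and $\rho-\theta\rho$ for $\eta^-$. For any intermediate value of this parameter, the density with respect to the original product measure is at most $(1+3\theta)^{|\mathcal{N}_S|}$, which is at most $e^3$ on $\mathcal{G}$. Russo's formula then gives
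$$E\big[f(\eta^+)-f(\eta^-)\mid\text{arrows}\big]\leq e^3\theta\sum_{a\in\mathcal{N}_S}I_a\qquad\text{on }\mathcal{G}.$$
Using (b) and (\ref{good}), we obtain
$$E[\Var_Sf]\leq e^3\lambda^8\,E\Big[\one_{\mathcal{G}}\sum_{a\in\mathcal{N}_S}I_a\Big]+\lambda^{16}L^{-100}.$$
On $\mathcal{G}$, each site belongs to a bounded number of the sets $\mathcal{N}_S$. Summing over the blocks, and using (\ref{osss}) and (\ref{reveal}), we get (\ref{diff}). \qed

\subsection{Proof of Lemma \ref{resample}}
Let $\chi_s(x)=1$ if the ancestor of $(x,s)$ is marked, and $\chi_s(x)=0$ otherwise. The \emph{hidden set} $H$ consists of
\begin{itemize}
\item the marked sites of $S$;
\item the triples $(x,y,s)$ with $x\in S$ and $\chi_{s-}(x)=\chi_{s-}(y)=1$.
\end{itemize}
Let $\omega'$ be an independent copy of $\omega$. We obtain $\hat\omega$ from $\omega$ by replacing the initial opinions and the arrows in $H$ by those of $\omega'$ in $H$.

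An $\omega$-dual path that ends at an unmarked site stays in $\{\chi=0\}$, so it meets nothing that has been replaced. The same is true of a path that avoids $S$. This gives (a).

For (b), we use the following filtration. It starts with the marks and the part $\omega_{S^c}$ of $\omega$ outside $S$. It then reveals the initial opinions of $\omega$ and $\omega'$ in $S$, one site at a time, and finally their arrows at sites of $S$, in chronological order. The set $H$ is predictable.

Let $\Pi$ denote the centred noise $\omega_S$. Thus $\int\varphi\,d\Pi$ is the sum of $\sum_{x\in S}\varphi(x)(\eta_0(x)-\rho)$ and of the integral of $\varphi$ against the compensated process of arrows. Let $\nu$ be the deterministic measure for which $E(\int\varphi\,d\Pi)^2=E\int\varphi^2d\nu$ when $\varphi$ is predictable. Define $\Pi'$ and $\hat\Pi$ in the same way, so that
$$d\hat\Pi=\one_{H^c}\,d\Pi+\one_H\,d\Pi'.$$
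The arrows of $\hat\omega_S$ have the same deterministic compensator as those of $\omega_S$. By Watanabe's characterization they form a Poisson process in our filtration. It follows that $\hat\omega$ has the law of $\omega$.

By the martingale representation theorem, there is a predictable $\varphi$, which is a function of $\omega$ only, such that
$$f(\eta_t)=E[f\mid\omega_{S^c}]+\int\varphi\,d\Pi,\qquad f(\hat\eta_t)=E[f\mid\omega_{S^c}]+\int\hat\varphi\,d\hat\Pi,$$
where $\hat\varphi=\varphi(\hat\omega)$. Set $V=\int\one_H\varphi\,d\Pi$. Then $E[Vf(\eta_t)]=E[V^2]$. On the other hand $E[Vf(\hat\eta_t)]=0$, because $V$ is orthogonal both to integrals against $\one_{H^c}\,d\Pi$ and to integrals against $d\Pi'$. The Cauchy--Schwarz inequality gives
$$E[V^2]\leq E\big[(f(\eta_t)-f(\hat\eta_t))^2\big].$$
Given $\omega$, a site or a triple is hidden as soon as one or two specified ancestors are marked. This has probability at least $\theta^2$. Hence
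$$E[V^2]=E\int\one_H\varphi^2\,d\nu\geq\theta^2E\int\varphi^2\,d\nu=\theta^2E[\Var_Sf].\qed$$

\subsection{General initial states}
We now replace the product measure by any configuration whose local density exceeds $1/2$.

\begin{proposition}\label{local}
Let $\varepsilon>0$ and $D\geq1$. The following holds for $L$ large enough, with $\lambda=\log L$. If $L^2\lambda^{-D}\leq\sigma\leq L^2\lambda^D$ and $Q_\sigma\zeta\geq\frac12+\varepsilon$ on $B(z,2L)$, then
$$P_\zeta\big(\eta_\sigma\in\DD^1(z,L)\big)\geq1-\lambda^{-2}.$$
\end{proposition}

\begin{proof}
Set $s=L^2\lambda^{-K-D-4}$, $s'=s\lambda^{-K-D-9}$ and $\zeta'=\eta_{\sigma-s-s'}$. We first check that, except with probability $\lambda^{-3}$,
\begin{equation}\label{dense}
Q_{s'}\zeta'\geq\tfrac12+\tfrac\varepsilon2\qquad\text{on }B(z,2L).
\end{equation}
The mean of $Q_{s'}\zeta'(x)$ is $Q_{\sigma-s}\zeta(x)$, which equals $Q_\sigma\zeta(x)+o(1)$ by (\ref{lip}). Lemma \ref{conc} applies with $\beta=O(\log\lambda/\lambda)$. So a deviation of $\varepsilon/4$ at a given site has probability smaller than any power of $1/\lambda$. By (\ref{lip}), it is enough to consider a net of mesh $\sqrt{s'}/\lambda$, whose cardinality is bounded by a power of $\lambda$. This proves the claim.

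Now fix $\zeta'$ satisfying (\ref{dense}), and run the dual paths from $B(z,L)\times\{\sigma\}$ for time $s+s'$. By (\ref{exit}), they stay in $B(z,2L)$ except with probability $CL^2e^{-c\lambda^4}$. By Arratia's inequality and (\ref{ps}), the expected number of coalescences in this disc between the dual times $s$ and $s+s'$ is at most
$$CL^2s'p_s^2\leq C\lambda^{-3}.$$
Up to an error $C\lambda^{-3}$, we may therefore let the particles present at dual time $s$ continue as independent walks. Given their positions $a_1,\dots,a_n\in B(z,2L)$ at that time, they then receive independent opinions with parameters $Q_{s'}\zeta'(a_j)\geq\frac12+\frac\varepsilon2$. The resulting configuration in $B(z,L)$ dominates that of $\eta_s$ under $P_{(1+\varepsilon)/2}$. We conclude by Theorem \ref{sharp}.
\end{proof}

\section{Clusters and interfaces}

\subsection{The radius of a cluster}

\begin{proposition}\label{radius}
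For every $\alpha\in(0,1)$, uniformly in the configuration $\zeta$ and the site $x$,
$$P_\zeta\big(\eta_t(x)=1,\ r_t(x)\leq t^{\alpha/2}\big)-\tfrac12F_{Q_t\zeta(x)}(\alpha)\underset{t\to\infty}{\longrightarrow}0.$$
\end{proposition}

\begin{proof}
We take $x=0$; the proof is the same at any site. By compactness, it is enough to consider initial states $\zeta_t$ with $Q_t\zeta_t(0)\to y$.

Fix $\varepsilon>0$ and a large integer $k_0$, and set $\sigma_k=k^24^k$. Let $\mathcal{H}$ be the event that $\eta_t$ is constant on $B(0,2^{k_0})$ and that, for all $k\geq k_0$ with $\sigma_k\leq t$,
$$M_{\sigma_k}\geq\tfrac12+\varepsilon\ \Rightarrow\ \eta_t\in\DD^1(0,2^k),\qquad M_{\sigma_k}\leq\tfrac12-\varepsilon\ \Rightarrow\ \eta_t\in\DD^0(0,2^k).$$
By (\ref{lip}), the function $Q_{\sigma_k}\eta_{t-\sigma_k}$ varies by at most $C/k$ on $B(0,2^{k+1})$. The Markov property and Proposition \ref{local} show that each implication fails with probability at most $C/k^2$. Since the walk is recurrent, the dual paths from $B(0,2^{k_0})$ all coalesce with probability tending to $1$. Thus
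$$\limsup_{t\to\infty}P(\mathcal{H}^c)\leq C/k_0.$$

Let $i=\eta_t(0)$. We use two geometric facts.
\begin{enumerate}
\item[(i)] If $\eta_t\in\DD^{1-i}(0,2^k)$, then $r_t(0)<2^k$.
\item[(ii)] If $\eta_t$ is constant on $B(0,2^{k_0})$ and $\eta_t\in\DD^i(0,2^j)$ for $k_0<j\leq k$, then $r_t(0)\geq2^k-2$.
\end{enumerate}
The first is clear. If the second failed, then, $\LL$ being a triangulation, the cluster would be surrounded by a circuit of opinion $1-i$ contained in $B(0,2^k)$. Let $j$ be minimal such that $B(0,2^j)$ contains this circuit. Then $j>k_0$, and the circuit has diameter at least $2^{j-1}$, a contradiction.

Define
$$J^t(\alpha)=\min\big\{1-|M_{\sigma_k}-\eta_t(0)|:\ k\geq k_0,\ \sigma_k\leq t^\alpha\big\}.$$
This is the smallest local density of the opinion of the origin, over the scales up to $t^{\alpha/2}$. Let $\alpha<\alpha'<1$. By (i) and (ii), on $\mathcal{H}$ and for large $t$,
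\begin{equation}\label{imp}
J^t(\alpha)\leq\tfrac12-\varepsilon\ \Rightarrow\ r_t(0)\leq t^{\alpha/2},\qquad J^t(\alpha')\geq\tfrac12+\varepsilon\ \Rightarrow\ r_t(0)>t^{\alpha/2}.
\end{equation}

For $0<\alpha\leq1$, the pair $(\eta_t(0),J^t(\alpha))$ converges in law to $(Y_\infty,J(\alpha))$, where
$$J(\alpha)=\inf\{1-|Y_\tau-Y_\infty|:\ \tau\geq\log(1/\alpha)\}.$$
Indeed, Lemma \ref{FW} deals with the scales $\sigma\geq\sigma^*:=t^{\exp(-T)}$, for any fixed $T$. For the smaller scales, Doob's inequality gives
$$P\Big(\sup_{\sigma\leq\sigma^*}|M_\sigma-M_{\sigma^*}|>\delta\Big)\leq\delta^{-2}E[M_{\sigma^*}(1-M_{\sigma^*})],$$
and the right-hand side converges to $\delta^{-2}y(1-y)e^{-T}$.

When $Y$ reaches $1/2$, it immediately visits both sides of $1/2$, and it then ends at $1$ with probability $1/2$. Hence $J(\alpha)\neq1/2$ almost surely, and
$$\mathbf{P}_y\big(Y_\infty=1,\ J(\alpha)<\tfrac12\big)=\tfrac12F_y(\alpha).$$
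We conclude from (\ref{imp}) by letting $t\to\infty$, then $k_0\to\infty$, $\varepsilon\to0$ and $\alpha'\downarrow\alpha$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Under $P_\rho$, $Q_t\eta_0(0)\to\rho$ in probability. The statement on $r_t(0)$ follows from Proposition \ref{radius}, applied to each of the two opinions.

Since $|\mathcal{C}_t(0)|\leq C(1+r_t(0))^2$ and $F_\rho$ is continuous, we also get
$$\liminf_{t\to\infty}P_\rho(|\mathcal{C}_t(0)|\leq t^\alpha)\geq F_\rho(\alpha).$$
For the reverse bound we keep the notation of the last proof. Let $L=2^k$, where $k$ is maximal with $\sigma_k\leq t^{\alpha'}$. Call a site $x$ \emph{thin} if
$$\eta_t\in\DD^{\eta_t(x)}(x,L),\qquad r_t(x)\geq L-2,\qquad|\mathcal{C}_t(x)|\leq t^\alpha.$$
If $x$ is thin, then $B(x,L/2)\setminus B(x,L/4)$ contains a circuit of its opinion around $x$. This circuit meets the cluster of every thin site of $B(x,L/4)$ that has the same opinion. Hence $B(0,L/8)$ contains at most $2t^\alpha$ thin sites. By translation invariance, the origin is thin with probability at most $Ct^\alpha/L^2$, which tends to $0$.

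On $\mathcal{H}\cap\{J^t(\alpha')\geq\frac12+\varepsilon\}$, the origin is thin unless $|\mathcal{C}_t(0)|>t^\alpha$. Taking limits as before, we get $\limsup_t P_\rho(|\mathcal{C}_t(0)|\leq t^\alpha)\leq F_\rho(\alpha)$.

It remains to study infinite clusters. By Proposition \ref{radius},
$$\limsup_{t\to\infty}P_\rho(\eta_t(0)=1,\ r_t(0)=\infty)\leq\rho-\tfrac12F_\rho(\alpha),$$
and the right-hand side tends to $(2\rho-1)^+$ as $\alpha\to1$.

Now let $\rho>1/2$. We claim that, with probability tending to $1$, $\eta_t\in\DD^1(0,2^k)$ for all $k$ such that $\sigma_k>t$. If $t\leq4^k(k\log2)^{-K}$, Theorem \ref{sharp} bounds the probability of failure by $2^{-10k}$. For the remaining $k$, we apply Proposition \ref{local} with $\sigma=t$ and $D=K$. By Hoeffding's inequality and (\ref{lip}), its hypothesis on $Q_t\eta_0$ holds except with probability exponentially small in $t$. The probability of failure is then at most $C/k^2$. Summing over $k$ proves the claim.

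By the claim and (ii), the origin belongs to an infinite cluster of ones on the event $\mathcal{H}\cap\{\eta_t(0)=1,\ J^t(1)\geq\frac12+\varepsilon\}$, up to an event of vanishing probability. Since $\mathbf{P}_\rho(\inf_\tau Y_\tau>\frac12)=2\rho-1$, the proof is complete. \qed

\subsection{Proof of Theorem \ref{single}}
Set
$$h(x)=\one_{\{x\in\xi_t^0\}}\big(\one_{\{r_t(x)\leq t^{\alpha/2}\}}-G(\alpha)\big).$$
We must show that $E|\sum_xh(x)|\to0$. Fix $\gamma\in(\alpha,1)$, and let $\sigma=t^\gamma$, $\mathcal{F}=\mathcal{F}_{t-\sigma}$ and $M(x)=P(x\in\xi_t^0\mid\mathcal{F})$. Note that $\sum_xM(x)=|\xi^0_{t-\sigma}|$.

We first show that the sum is close to its conditional expectation. Let $R=\sqrt\sigma(\log t)^2$. Set $\tilde h(x)=h(x)$ if no dual path from $B(x,t^{\alpha/2}+2)$ moves by more than $R$ during $[t-\sigma,t]$, and $\tilde h(x)=0$ otherwise. By translation invariance, $E\sum_x|h(x)-\tilde h(x)|$ is at most the probability that this condition fails at the origin. This tends to $0$ by (\ref{exit}). Given $\mathcal{F}$, the variables $\tilde h(x)$ and $\tilde h(x')$ are independent when $|x-x'|>4R$. The conditional variance of $\sum_x\tilde h(x)$ is therefore at most $CR^2|\xi^0_{t-\sigma}|$. Since
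$$R\,E\big[|\xi^0_{t-\sigma}|^{1/2}\big]\leq R\,p_{t-\sigma}^{1/2}\longrightarrow0,$$
it remains to bound $A_t=E\sum_x|E[h(x)\mid\mathcal{F}]|$.

We have $|E[h(x)\mid\mathcal{F}]|\leq M(x)$. By Proposition \ref{radius}, with a uniform error,
$$E[h(x)\mid\mathcal{F}]=M(x)\big(\Phi(M(x),\alpha/\gamma)-G(\alpha)\big)+o(1).$$
Let $\mathsf{W}$ be a random variable with law $E\sum_xM(x)\delta_{M(x)}$. Treating separately the sites where $M(x)<\varepsilon$, we get
\begin{equation}\label{At}
A_t\leq P(\mathsf{W}<\varepsilon)+o(1)/\varepsilon+E\big|\Phi(\mathsf{W},\alpha/\gamma)-G(\alpha)\big|.
\end{equation}
For a site $a$, let $w_a$ be the $q_\sigma$-measure of the set of its descendants at time $t-\sigma$. Then $\sum_aw_a=1$ and, by translation invariance, $\mathsf{W}$ has law $E\sum_aw_a\delta_{w_a}$. In particular, $E[\mathsf{W}]=m(\sigma,t)\to1-\gamma$. Since $\Phi$ is bounded and continuous, the last term of (\ref{At}) is small for large $t$ when $\gamma$ is close to $1$.

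Finally we show that $\lim_{\varepsilon\to0}\limsup_tP(\mathsf{W}<\varepsilon)=0$ for fixed $\gamma$. This probability is the mean of $\Sigma=\sum_aw_a\one_{\{w_a<\varepsilon\}}\leq1$. Under $P_\rho$ we have $M_\sigma=\sum_aw_a\eta_0(a)$. Chebyshev's inequality, applied conditionally on the arrows, gives
$$P(\Sigma\geq\delta)\leq P_\rho(M_\sigma\geq\rho\delta/2)+4\varepsilon/(\rho\delta)^2.$$
By Lemma \ref{FW}, the upper limit of the first term on the right is at most $\mathbf{P}_\rho(Y_{\log(1/\gamma)}>0)$. Let $\varepsilon$, then $\rho$, then $\delta$ tend to $0$. This completes the proof. \qed

\subsection{Proof of Theorem \ref{interface}}
Let $u$ be equal to the frozen opinions outside $U$, and harmonic in $U$ with these boundary values. Then $\Gamma\cap U=\{u=1/2\}$. Outside a bounded neighbourhood of $NU$, the path $\Gamma_N$ stays within bounded distance of $N\Delta$. It is also connected, and $\Gamma$ is a simple curve. By compactness, it is therefore enough to show that each $z\notin\Gamma$ has a neighbourhood which $N^{-1}\Gamma_N$ avoids with probability tending to $1$.

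Suppose for instance that $u(z)>1/2$. Choose $\varepsilon,\delta>0$ such that $u\geq\frac12+4\varepsilon$ on $B(z,5\delta)$. Set $L=\delta N$, $\lambda=\log L$ and $\sigma=L^2\lambda^{-3}$. The dual paths are now stopped at frozen sites. Let $T=N^2\lambda$, so that a dual path is stopped before time $T$ with probability $1-o(1)$. By the invariance principle, for any initial state and for $N$ large,
$$E[\eta_T(x)]\geq\tfrac12+3\varepsilon\qquad\text{on }B(Nz,4L).$$
We apply Lemma \ref{conc} on a net, as in the proof of (\ref{dense}). It shows that $Q_\sigma\eta_T\geq\frac12+\varepsilon$ on $B(Nz,2L)$ with probability tending to $1$.

From time $T$ on, let $\eta'$ be the model that starts from $\eta_T$ and uses the same arrows, but has no frozen voters. All frozen voters in $B(Nz,2L)$ have opinion $1$. Hence $\eta_{T+\sigma}\geq\eta'_{T+\sigma}$ on $B(Nz,L)$, unless a dual path from this disc leaves $B(Nz,2L)$ within time $\sigma$. That event has vanishing probability by (\ref{exit}). By Proposition \ref{local}, the stationary configuration thus belongs to $\DD^1(Nz,L)$ with probability tending to $1$. On this event $\Gamma_N$ avoids $B(Nz,L/2)$, because the zeros along $\Gamma_N$ form a connected set. \qed

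\section{Results on the local density and on crossings}

\subsection{Proof of Lemma \ref{conc}}
Let $X_v=E_\zeta[X\mid\mathcal{F}_v]$. From any initial state, the covariance of the opinions at two sites is at most the probability that their dual paths meet. By the strong Markov property and (\ref{meet}), the conditional variance of $X$ at any stopping time is at most $m(s,\sigma)\leq\beta$. The martingale $X_v$ is an affine function of $\eta_v$, in which each unfrozen site has a weight at most $C/s$. So its jumps are at most $\sqrt\beta$. Both statements remain true when dual paths are stopped at frozen sites.

Consider the successive times at which the martingale has moved by $2\sqrt\beta$ since the previous such time. By Doob's inequality, each of them occurs with conditional probability at most $1/4$. Each displacement is at most $3\sqrt\beta$. The lemma follows. \qed

\subsection{Proof of Lemma \ref{FW}}
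Fix $\tau\geq0$ and $h>0$. Let $\sigma=t^{\exp(-\tau)}$, $s=t^{\exp(-\tau-h)}$ and $\zeta=\eta_{t-\sigma}$. If $Z,Z'$ are independent walks from $0$, duality gives
$$E[M_s(1-M_s)\mid\mathcal{F}_{t-\sigma}]=E\big[\zeta(Z_\sigma)(1-\zeta(Z'_\sigma));\ Z\neq Z'\text{ on }[s,\sigma]\big],$$
where $\zeta$ is held fixed on the right. Let $\sigma'=\sigma/\log\sigma$. By (\ref{meet}), replacing $[s,\sigma]$ with $[s,\sigma']$ causes an error $o(1)$. We then use the Markov property at time $\sigma'$. By (\ref{lip}), both $Q_{\sigma-\sigma'}\zeta(Z_{\sigma'})$ and $Q_{\sigma-\sigma'}\zeta(Z'_{\sigma'})$ equal $M_\sigma+o(1)$ in probability, uniformly in $\zeta$. Since $m(s,\sigma')\to1-e^{-h}$, we obtain, with a uniform error,
\begin{equation}\label{het}
E[Y^t_{\tau+h}(1-Y^t_{\tau+h})\mid\mathcal{F}_{t-\sigma}]=e^{-h}\,Y^t_\tau(1-Y^t_\tau)+o(1).
\end{equation}

Each $Y^t$ is a martingale with values in $[0,1]$. As in Section 5.1, its increment over a time $h$ after a bounded stopping time has variance at most $h+o(1)$, and its jumps on compact intervals tend to $0$ uniformly. By Aldous' criterion the family is tight, and every limit $Y$ is a continuous martingale. By (\ref{het}), $e^\tau Y_\tau(1-Y_\tau)$ is also a martingale. It\^o's formula then gives $d\langle Y\rangle_\tau=Y_\tau(1-Y_\tau)\,d\tau$, which characterizes the Fisher--Wright diffusion. \qed

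\subsection{Proof of Lemma \ref{rsw}}
The strategy is that of \cite{KST}: if circuits are unlikely over a range of scales, crossings are forced through a small disc, where they can be joined.

Extend the configuration linearly on each triangle. A $1$-path is a curve on which this extension exceeds $1/2$, and a $0$-path is one on which it is less than $1/2$. Such curves follow lattice paths of the same opinion. Paths are $1$-paths unless stated otherwise; all probabilities are the same for $0$-paths. Write $\mathcal{R}(a,b)=[-a,a]\times[-b,b]$. If the boundary of a rectangle in general position is cut into four arcs, then either a $1$-path joins the first arc to the third, or a $0$-path joins the second to the fourth, but not both. All lengths below exceed a large constant. We change them by $O(1)$ when needed, so that rectangles are in general position and the translations and reflections we use preserve $\LL$.

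\smallskip\noindent\emph{Step 1: gluing.} Consider the following events, and those obtained by exchanging the axes:
\begin{enumerate}
\item[(a)] a horizontal crossing of $\mathcal{R}(a,b)$, with $a=100b$;
\item[(b)] a circuit around $0$ in $B(0,2b)\setminus B(0,b)$;
\item[(c)] a \emph{hook},\ that is, a path in $\mathcal{R}(a,b)$ that starts on the top side at abscissa at least $w$, and ends either on the left side, or on the top or bottom side at abscissa at most $-w$;
\item[(d)] a horizontal crossing of $\mathcal{R}(a,b)$ together with a vertical crossing of $\mathcal{R}(a-w,b)$.
\end{enumerate}
Rotated and translated copies of (a) cross each other and produce circuits. A row of translates of (b), or of (d), produces (a) with $b$ replaced by at most $3b$. A hook and its mirror image together contain an arch over the segment $[-w,w]$ of the top side. A row of such arches blocks every vertical crossing by a $0$-path, and so produces (a).

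By positive association, there is thus a constant $C$ with the following property. Suppose that one of these events has probability at least $x$, that $n\geq10^4\max(a,b)$, and that the ratios of the lengths involved, including $n$, are at most $10^{40}$. Then
\begin{equation}\label{glue}
\kappa(n)\geq x^C.
\end{equation}

Let $n_1$ be a large constant and $N\geq10^8n_1$. By positive association, $\kappa(n_1)$ is bounded below by a constant. Fix $\delta>0$ smaller than this constant and than $10^{-4C}$. Let $m\geq n_1$ be the largest integer such that $m\leq10^{-8}N$ and $\kappa(m)\geq\delta$. If $m\geq10^{-24}N$, then $\kappa(N)\geq\delta^C$ by (\ref{glue}), and we are done.

Otherwise, let $\ell_j=10^{7j}m$ for $0\leq j\leq J$, where $J\geq1$ is maximal with $\ell_J\leq10^{-16}N$. We have $\kappa(10^8\ell_j)<\delta$. By (\ref{glue}), each of the events (a)--(d) has probability less than $10^{-4}$ when its lengths lie in $[10^{-12}\ell_j,10^3\ell_j]$.

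\smallskip\noindent\emph{Step 2: crossings with prescribed ends.} We describe level $j$ when $j$ is even. When $j$ is odd, the axes are exchanged. Let $b=\ell_j$ and $w=10^{-12}\ell_j$. Let $a$ be the largest integer such that $\mathcal{R}(a,b)$ is crossed horizontally with probability at least $1/2$. By duality, $\mathcal{R}(a+1,b)$ is crossed vertically with probability at least $1/2$. The bound on (a), in both directions, gives $b/200\leq a\leq100b$.

By the bound on (d) and positive association, a vertical crossing of $\mathcal{R}(0.9a,b)$ and a horizontal crossing of $\mathcal{R}(1.1a,b)$ each have probability at most $2\cdot10^{-4}$. It follows that each of the next two events has probability at least $1-10^{-3}$:
\begin{enumerate}
\item[(H)] a horizontal crossing of $\mathcal{R}(0.9a,b)$ with both ends within $w$ of the horizontal axis;
\item[(V)] a vertical crossing of $\mathcal{R}(1.1a,b)$ with both ends within $w$ of the vertical axis.
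\end{enumerate}
Indeed, if one of them fails, the dual $0$-path is either one of the two unlikely crossings just mentioned, or one of the four reflections of a hook.

\smallskip\noindent\emph{Step 3: walls.} A \emph{wall} at level $j$ is a path in $[-0.1a,1.5a]\times[-b,b]$ from $B(0,m)$ to the right side of this rectangle. We show by induction that, at each level, a wall exists with probability at least $1/2$. At level $0$, it is enough to translate (H) so that it starts in $B(0,m)$.

Assume the claim at a level $j<J$, say even. Call \emph{rung} a vertical crossing of $\mathcal{R}(1.2a,b)$ with both ends within $0.06a$ of the vertical axis. Suppose that there are a wall, a mirror image of a wall, and a rung avoiding $B(0,m)$. The rung must then meet one of the two walls. This produces a reflected or translated hook, in $[-1.5a,1.2a]\times[-b,b]$ or in its mirror image. By positive association, a rung avoiding $B(0,m)$ exists with probability at most $8\cdot10^{-4}$.

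Next, take the two translates of (V) by $\pm0.05a$ in the horizontal direction, realized by $0$-paths. Take also the event (H) at level $j+1$, which provides a vertical $1$-path. Translate it so that this path starts on the line $\{y=-b\}$, within $a/500$ of the vertical axis, and stays above that line. Until it first reaches $\{y=b\}$, the path is trapped between the two $0$-paths, so this initial piece is a rung. With probability at least $1-4\cdot10^{-3}$, all these paths exist and every rung visits $B(0,m)$. The part of the $1$-path that follows its first visit to $B(0,m)$ then contains a wall at level $j+1$. This completes the induction.

\smallskip\noindent\emph{Step 4: conclusion.} At level $J$, with the axes exchanged if $J$ is odd, take a wall, a mirror image of a wall, and a circuit around $0$ in $B(0,2m)\setminus B(0,m)$. Together they cross $\mathcal{R}(1.5a,b)$ horizontally. If we add a vertical crossing of $\mathcal{R}(a+1,b)$, we obtain an event of type (d) with probability at least $\delta/8$. By (\ref{glue}), $\kappa(N)\geq(\delta/8)^C$. \qed

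\begin{thebibliography}{99}
\bibitem{AB} C. Alves and R. Baldasso, Sharp threshold for two-dimensional majority dynamics percolation, arXiv:1912.06524.
\bibitem{A} R. Arratia, Limiting point processes for rescalings of coalescing and annihilating random walks on $\mathbb{Z}^d$, \emph{Ann. Probab.} 9 (1981).
\bibitem{BCG} M. Bramson, J. T. Cox and D. Griffeath, Consolidation rates for two interacting systems in the plane, \emph{Probab. Theory Related Fields} 73 (1986).
\bibitem{BCLG} M. Bramson, J. T. Cox and J.-F. Le Gall, Super-Brownian limits of voter model clusters, \emph{Ann. Probab.} 29 (2001).
\bibitem{BG} M. Bramson and D. Griffeath, Asymptotics for interacting particle systems on $\mathbb{Z}^d$, \emph{Z. Wahrsch. Verw. Gebiete} 53 (1980).
\bibitem{CS} P. Clifford and A. Sudbury, A model for spatial conflict, \emph{Biometrika} 60 (1973).
\bibitem{CDP} J. T. Cox, R. Durrett and E. Perkins, Rescaled voter models converge to super-Brownian motion, \emph{Ann. Probab.} 28 (2000).
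\bibitem{CG} J. T. Cox and D. Griffeath, Diffusive clustering in the two dimensional voter model, \emph{Ann. Probab.} 14 (1986).
\bibitem{DRT} H. Duminil-Copin, A. Raoufi and V. Tassion, Exponential decay of connection probabilities for subcritical Voronoi percolation in $\mathbb{R}^d$, \emph{Probab. Theory Related Fields} 173 (2019).
\bibitem{GP} C. Godr\`eche and M. Picco, Interfaces of the two-dimensional voter model in the context of SLE, arXiv:2405.20885.
\bibitem{H} T. E. Harris, A correlation inequality for Markov processes in partially ordered state spaces, \emph{Ann. Probab.} 5 (1977).
\bibitem{HL} R. Holley and T. M. Liggett, Ergodic theorems for weakly interacting infinite systems and the voter model, \emph{Ann. Probab.} 3 (1975).
\bibitem{HMN} M. Holmes, Y. Mohylevskyy and C. M. Newman, The voter model chordal interface in two dimensions, arXiv:1409.0136.
\bibitem{K} M. Kimura, Solution of a process of random genetic drift with a continuous model, \emph{Proc. Natl. Acad. Sci. USA} 41 (1955).
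\bibitem{KST} L. K\"ohler-Schindler and V. Tassion, Crossing probabilities for planar percolation, \emph{Duke Math. J.} 172 (2023).
\bibitem{LL} G. F. Lawler and V. Limic, \emph{Random Walk: A Modern Introduction}, Cambridge University Press, 2010.
\bibitem{M} M. Merle, Hitting probability of a distant point for the voter model started with a single one, arXiv:math/0609826.
\bibitem{OSSS} R. O'Donnell, M. Saks, O. Schramm and R. Servedio, Every decision tree has an influential variable, \emph{Proc. 46th FOCS} (2005).
\bibitem{RV} B. R\'ath and D. Valesin, Percolation on the stationary distributions of the voter model, \emph{Ann. Probab.} 45 (2017).
\bibitem{TCP} A. Tartaglia, L. F. Cugliandolo and M. Picco, Percolation and coarsening in the bidimensional voter model, arXiv:1506.05321.
\end{thebibliography}

\end{document}
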